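# Lifting Matrix–Vector Queries to Two-Party Communication over the Reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iterative methods in distributed linear algebra and optimization typically let the nodes exchange products of their local data with vectors. Many lower bounds are known for such methods, but they do not cover protocols that send arbitrary bits. In this paper, we consider two nodes that hold the factors of a real $d\times d$ matrix, with inner dimension $O(d\log^3 d)$. We prove that any randomized protocol between them can be simulated by an adaptive matrix–vector algorithm, whose number of queries is, up to a factor $O(\log d)$, the number of bits sent divided by the bit length of a vector. The simulation holds for every log-concave input distribution with entries of $O(\log d)$ bits, and for every input with entries of polynomially many bits. As an application, we determine the randomized communication complexity of the sign of a determinant up to logarithmic factors.

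## 1 Introduction

Matrix–vector products are the basic operation of Krylov methods, of gradient methods, and of dual decomposition. Their number is by now well understood for many tasks, among which principal component analysis [1], linear regression [2], Gaussian sampling [3], and a variety of matrix properties [4]. When the data are stored at different nodes, each product is realized by exchanging vectors. Query upper bounds thus give communication upper bounds, and communication lower bounds give query lower bounds.

Whether the implication can be reversed is a much harder question, since a node knows all of its own data and may send any function of them. Lower bounds for distributed numerical problems have therefore often been proven for restricted protocols, such as those with smooth real messages [5] or with iterates in a prescribed span [6]. Unrestricted protocols have been studied one problem at a time, starting with Tsitsiklis and Luo [7] and more recently in [8, 9]. The sharpest results concern exact or finite-field computation [10, 11, 12], and they do not tolerate a perturbation of the input.

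For Boolean problems, the reverse implication is provided by *lifting theorems* [13, 14, 15]. They convert a protocol into a decision tree, by querying every part of the input that the messages have made predictable. Their proofs use the fact that the inner product modulo two of two unpredictable strings is almost uniform. Over the reals this fails: a few bits per coordinate bias an inner product without making either vector predictable. The closest real-valued tools we know concern a single inner product or a single vector. They are the Radon transform estimates of Klartag and Regev [16] and of Ghadiri et al. [9].

In this paper, we prove a lifting theorem for real matrix–vector queries. We are not aware of an earlier one in the literature. We make three contributions.

First, we simulate every two-party protocol by a matrix–vector algorithm, under any log-concave distribution of the matrix. The inner dimension is nearly linear, the precision is polynomial, and the number of queries is optimal up to $O(\log d)$.

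Then, we remove the distributional assumption when the entries have polynomially many bits. In this regime, exchanging matrix–vector products is a nearly optimal protocol for every problem whose complexity is insensitive to a small backward error.

Finally, we show that the sign of the determinant of an $n\times n$ matrix of $b$-bit integers requires $\Omega(n^2b/\log^4n)$ bits of randomized communication.

**Organization.** Section 2 states the problem, and Section 3 reviews the easy direction. Section 4 collects auxiliary facts. The main results are in Section 5, and they are proven in Sections 6 and 7. Section 8 treats the determinant. Open questions and conclusions follow in Sections 9 and 10.

## 2 Problem Formulation

**Notation.** The Euclidean and operator norms are written $\|\cdot\|$, and $\|\cdot\|_\infty$ is the largest absolute entry. We set $\mathcal K:=[-1,1]^{d\times d}$. For a subspace $V$, $P_V$ is the orthogonal projector. For $B\in\mathbb R^{D\times d}$, the *rows of $B$ outside $V\subseteq \mathbb R^D$* are $P_{V^\perp}B$, while $BX$ is the restriction of $B$ to a subspace $X\subseteq\mathbb R^d$. A *Gaussian matrix on $V$* has independent $N(0,P_V)$ columns. We write $(u)_+:=\max\{u,0\}$, and $c$ is a positive absolute constant that may change from line to line.

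**Formulation.** Let $d\ge2$, and let $N\ge(c_0d)^{20}$ be a precision parameter, where $c_0$ is a large absolute constant. We set
$$K:=10^4,\quad L:=\lceil\log_2d\rceil+2,\quad m:=48KL^2d,\quad D:=2d+2Lm-1,\quad \eta:=N^{-32}.$$
Two nodes, Alice and Bob, hold $A,B\in\mathbb R^{D\times d}$, and they want to solve a problem about the matrix $A^{\mathsf T}B/\eta$.

**Assumption 2.1** *(Protocols)* The nodes exchange at most $C$ bits, in any number of rounds. They may use shared randomness and any measurable local computation. The transcript, which includes the shared randomness, determines the output.

**Assumption 2.2** *(Query algorithms)* An algorithm accesses $M\in\mathbb R^{d\times d}$ through adaptively chosen exact products $Mx$ and $M^{\mathsf T}y$. It may be randomized, and only the products are counted.

**Research problem:** *given any protocol with $C$ bits, can one solve the same problem with about $C/(D\log N)$ matrix–vector queries?*

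**Sample applications.** Up to sign, $A^{\mathsf T}B$ is the Schur complement of
$$\begin{pmatrix}A^{\mathsf T}&0\\ I_D&B\end{pmatrix},\tag{1}$$
whose rows are divided between the nodes. Linear systems, determinants and conditioning questions for $A^{\mathsf T}B$ are therefore instances of the same questions in the usual row-partition model [8, 9], in dimension $O(d\log^3d)$.

## 3 Matrix–Vector Protocols

We first record the standard direction, in a form that accounts for rounding.

**Theorem 3.1** *Let $\|A\|,\|B\|\le\sqrt N$, let $M:=A^{\mathsf T}B/\eta$, and let $G$ be a standard Gaussian $d\times d$ matrix. The output of a $Q$-query algorithm on $M+N^{-2}G$ can be sampled, within total variation $1/N$, by a protocol with $O(QD\log N)$ bits.*

*Proof.* We may assume that the queries on each side are orthonormal, so that $Q\le2d$. Consider a right query $x$, and let $Y$ be the span of the earlier left queries. The component of the answer in $Y$ is already known. Given the past, the remaining component is Gaussian, with mean $P_{Y^\perp}Mx$ and covariance $N^{-4}P_{Y^\perp}$.

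Bob sends $Bx$, and Alice returns its product with $A^{\mathsf T}/\eta$, both rounded to precision $N^{-40}$. This gives $Mx$ within $N^{-6}$. The nodes add the Gaussian term using shared randomness, which costs at most $N^{-4}$ in total variation. Left queries are symmetric. ∎

## 4 Basic Relations

**Lemma 4.1** *For a probability measure $\nu$ on a Euclidean space, the centers of the balls of radius $r$ with mass at least $\kappa$ can be covered by at most $1/\kappa$ balls of radius $2r$.*

*Proof.* Take a maximal disjoint family of such balls and double the radii. ∎

**Lemma 4.2** *Let $\nu$ be a sub-probability measure on the ball of radius $R\ge1$ in $\mathbb R^{2m}$, which gives mass at most $\kappa\le1$ to every set of diameter at most $1$. Let $F$ be a uniformly random $m$-dimensional subspace, and let $\tau\ge2^{20}$. Except with probability $\tau^{-md/4}\kappa^{-2d}$,*
$$\nu\{b:\|P_Fb-z\|\le8/\tau\}\le2(17R)^d\kappa\qquad\text{for all }z.$$

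*Proof.* Let $\kappa':=(17R)^d\kappa$. Inside the ball, the $1/4$-neighborhood of an affine subspace of dimension less than $d$ is covered by $(17R)^d$ sets of diameter $1$. It therefore has mass at most $\kappa'$.

Call $(b_0,\dots,b_d)$ *spread* if each $b_i$, $i\geq1$, is at distance at least $1/4$ from the affine hull of its predecessors. If the conclusion fails for some $z$, the spread tuples in the corresponding set have $\nu^{\otimes(d+1)}$-mass at least $\kappa'^{\,d+1}\ge\kappa^{2d}$. For such a tuple, let $\Delta$ have columns $b_i-b_0$. Then $\det(\Delta^{\mathsf T}\Delta)\ge16^{-d}$, and Hadamard's inequality gives
$$w:=\frac{\det(\Delta^{\mathsf T}P_F\Delta)}{\det(\Delta^{\mathsf T}\Delta)}\le(64/\tau)^{2d}.\tag{2}$$

For a fixed tuple, $w$ is a product of independent $\mathrm{Beta}((m-i+1)/2,m/2)$ variables, $i=1,\dots,d$ [17, Section 3.3]. The moment of order $-m/4$ of each factor is a ratio of two Beta integrals, the numerator at most $1$ and the denominator at least $4^{-m}$. Hence (2) has probability at most $4^{md}(64/\tau)^{md/2}\le\tau^{-md/4}$. We integrate over the tuples and apply Markov's inequality. ∎

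**Lemma 4.3** *On a Euclidean space of dimension at most $d$, for every $T>0$, there is an integrable function $\psi$ with $0\le\hat\psi\le1$, with $\hat\psi=1$ on the ball of radius $T$, and with $\|\psi(\cdot+\beta)-\psi\|_1\le2(2d+1)T\|\beta\|$ for all $\beta$.*

*Proof.* We use the de la Vallée Poussin construction. Let $\hat\psi$ be the convolution of the indicators of the balls of radii $dT$ and $(d+1)T$, divided by the volume of the smaller ball. Cauchy–Schwarz and Plancherel give $\|\psi\|_1\le(1+1/d)^{d/2}\le2$. Since $\hat\psi$ is supported in the ball of radius $(2d+1)T$, Bernstein's inequality bounds the $L^1$ norm of each unit directional derivative by $(2d+1)T\|\psi\|_1$. ∎

The next fact is the functional form of the isoperimetric inequality in [18].

**Lemma 4.4** *If $\pi$ is a log-concave probability measure on a convex set of diameter $\Delta$ and $g$ is smooth, then $\mathbb E_\pi|g-\mathbb E_\pi g|\le\Delta\,\mathbb E_\pi\|\nabla g\|$.*

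We fix once and for all a smooth probability density $\chi$ supported in $[-1,1]$.

**Lemma 4.5** *Let $\varphi(z):=\prod_{i=1}^ns^{-1}\chi(z_i/s)$. Every partial derivative $\partial^k\varphi$ of order $k\le2$ satisfies*
$$\int\sup_{\|u\|_\infty\le s/n}|\partial^k\varphi(z+u)|\,dz\le cs^{-k}.$$

*Proof.* The supremum and the integral factorize. The differentiated factors contribute $cs^{-k}$ in total, and each remaining factor contributes at most $1+c/n$. ∎

## 5 Simulation of Arbitrary Protocols

We distribute a matrix $M\in\mathcal K$ between the nodes as follows, with $\varepsilon:=N^{-35}$.

---

**Random encoding of $M$**

1. Draw symmetric $d\times d$ matrices $S,S'$ and a $d\times d$ matrix $Z$, whose free entries are independent with density $\chi$. Set $\tilde M:=M+Z/N$ and
$$\Gamma:=\begin{pmatrix}I+S/(4d)&\eta\tilde M\\ \eta\tilde M^{\mathsf T}&I+S'/(4d)\end{pmatrix}.$$
2. Draw a uniformly random orthogonal decomposition of $\mathbb R^D$ into *blocks*: $H$, of dimension $2d+1$; $E_1,\dots,E_{L-1}$ and $F_1,\dots,F_{L-1}$, of dimension $m$; and $E^\circ,F^\circ$, of dimension $m-1$. Let $E$ and $F$ be the sums of the $E$-blocks and of the $F$-blocks.
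3. Draw a uniformly random orthonormal basis $(O,f)$ of $H$, where $f$ is the last vector. Set $(A_H\ \ B_H):=O\,\Gamma^{1/2}$.
4. With independent Gaussian matrices $G_1,G_2,G_3,G_4$ on $E$, $H+F$, $F$, $H+E$, respectively, output
$$A:=A_H+G_1+\varepsilon G_2,\qquad B:=B_H+G_3+\varepsilon G_4.$$

---

We have $A_H^{\mathsf T}B_H=\eta\tilde M$, and all other nonzero terms of $A^{\mathsf T}B$ carry a factor $\varepsilon$. Hence, with probability at least $1-e^{-cN}$,
$$\|A\|,\|B\|\le\sqrt N,\qquad\|A^{\mathsf T}B/\eta-M\|_\infty\le2/N.\tag{3}$$

**Theorem 5.1** *(Lifting) Let $\pi$ be a log-concave probability measure on $\mathcal K$. For every protocol with $C$ bits, there is an algorithm with at most*
$$Q:=\frac{16\,C}{m\log_2N}=O\Big(\frac{C\log d}{D\log N}\Big)$$
*queries that has the following property. For $M\sim\pi$, the pair ($M$, output of the algorithm on $M$) is within total variation $1/N$ of the pair ($M$, transcript of the protocol on the encoding of $M$).*

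**Corollary 5.2** *(Worst-case inputs) Let $0<\delta\le1/2$, and suppose also that $N\ge\delta^{-2d^2}$. Consider any relation between matrices and answers. Suppose that a protocol with $C$ bits returns, with probability at least $p$, a valid answer for $A^{\mathsf T}B/\eta$ whenever $\|A\|,\|B\|\le\sqrt N$. Then there is an algorithm with at most $Q$ queries that, for every $M$ with $\|M\|_\infty\le1/2$, returns with probability at least $p-2N^{-1/2}$ an answer valid for some $M'$ with $\|M'-M\|_\infty\le2\delta$.*

By Theorem 3.1, the query bound is optimal up to $O(\log d)$. Theorem 5.1 allows $N=\mathrm{poly}(d)$. It covers Gaussian ensembles with any mean and covariance, symmetric ones included, after scaling and restriction to $\mathcal K$.

The proof has two parts. In Section 6, following the principle of [13, 14, 15], each node announces the directions in which its matrix has become predictable. The announcements themselves leak information, so we organize them in $L$ levels, each of which repairs the leak of the previous ones. In Section 7, we show that the probability of the next message hardly depends on $M$ outside the announced directions. The algorithm then queries only those directions.

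## 6 Proof of Theorem 5.1: Predictable Directions

### 6.1 Preliminaries

By conditioning on the shared randomness, we take the protocol to be deterministic, with exactly $C\geq1$ bits. We assume $C\le dm\log_2N$, since otherwise $d$ queries reveal $M$. We set
$$F_L:=F^\circ+\mathbb Rf,\quad W_j:=F_1+\dots+F_j,\quad\theta:=Kd\ln N,\quad\theta_j:=3(L-j+1)\theta,\quad\tau:=N^{1/L},$$
and $\mathcal N:=\{\xi\in N^{-36}\mathbb Z^d:\|\xi\|\le N^{36}\}$. Our choice of parameters gives
$$\tau\ge2^{20},\qquad m\ln\tau=16\,\theta_1,\qquad CL|\mathcal N|\le e^{\theta/32}.\tag{4}$$

A *label* is a pair $(j,\xi)$, with level $j\le L$ and $\xi\in\mathcal N$. A *round* is one bit followed by a list of labels of its sender. A *record* $o$ is a sequence of rounds, the last of which may be unfinished. We let $X(o)$ and $Y(o)$ be the spans of the vectors in the labels of Bob and of Alice, respectively.

By induction on $j$, we define a set $\mathcal B_j(o)$, a measure $\nu_{j,o,B}$, and Bob's *test of level $j$ after $o$*.

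The set $\mathcal B_j(o)$ contains the matrices $B$ that agree with $o$ below level $j$. That is, Bob's bits in $o$ are those prescribed on input $B$, and the following holds for every prefix $o'$ of $o$ that ends with an entry of Bob.

- If the next entry of $o$ is a label $(i,\xi)$ with $i<j$, then, after $o'$, the tests of levels below $i$ fail and the test of level $i$ returns $\xi$.
- In all other cases, including $o'=o$, all tests of levels below $j$ fail after $o'$.

Let $B'$ be obtained from $B$ by replacing the block $P_{W_j}BP_{X(o)^\perp}$ with an independent standard Gaussian block. The measure $\nu_{j,o,B}$ is the law of $B'$ conditioned on $B'\in\mathcal B_j(o)$.

The test of level $j$ returns the first $\xi\in\mathcal N$, in a fixed order, such that
$$\operatorname{dist}(\xi,X(o))\ge N,\qquad\nu_{j,o,B}\{B':\|P_{F_j}(B'-B)\xi\|\le\tau^{-j}\}\ge e^{-\theta_j}.\tag{5}$$
It fails if there is no such $\xi$, or if the conditioning event is null. Alice's tests and her sets $\mathcal A_j(o)$ are defined in the same way from the $E$-blocks.

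In the *annotated protocol*, after each of its bits, the sender runs the tests of levels $1,\dots,L-1$ and appends the label of the lowest successful level. It repeats this until all these tests fail. Each node appends at most $d$ labels, because each label increases the dimension of its span. Three properties follow from the definitions.

- **(P1)** The test of level $j$ and the set $\mathcal B_{j+1}(o)$ depend on the blocks only through $F_1,\dots,F_j$. In particular, the annotated protocol does not use $f$.
- **(P2)** The measure $\nu_{j,o,B}$ depends on $B$ only through its rows outside $W_j$ and through $BX(o)$.
- **(P3)** A record $o$ of complete rounds, with labels of levels below $L$, is produced if and only if $A\in\mathcal A_L(o)$ and $B\in\mathcal B_L(o)$.

In the encoding, $B^{\mathsf T}f\sim N(0,\varepsilon^2I)$. We call *reference experiment* the variant in which $B^{\mathsf T}f\sim N(0,I)$. The encoding has density at most $\varepsilon^{-d}$ with respect to it.

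When analyzing Bob, we always condition on $A$, on $E_1,\dots,E_{L-1}$, on $W_L$, and on the rows of $B$ outside $W_L$. Since $P_{W_L}A$ is isotropic noise, the decomposition $(F_1,\dots,F_L)$ of $W_L$ and the unit vector $f\in F_L$ remain uniform. In the reference experiment, $P_{W_L}B$ is a Gaussian matrix on $W_L$ that is independent of them.

### 6.2 The last level is never needed

**Lemma 6.1** *Fix $\Gamma$. Consider the event that $\|B\|\le N$ and that either Bob appends more than $Q/2$ labels, or his test of level $L$ succeeds after some complete round. In the encoding, this event has probability at most $N^{-20}$. The same holds for Alice.*

*Proof.* Since $\varepsilon^{-d}e^{-\theta/20}\le N^{-20}$, it suffices to prove the bound $e^{-\theta/20}$ in the reference experiment.

We extend the run: whenever Bob's lower tests fail, he also runs the test of level $L$. If it succeeds, he appends its label and the run stops. This test fails after the empty record, and Alice's rounds do not affect it. Let $r_j$ be the number of Bob's labels of level $j$, and let $R_j:=r_j+\dots+r_L$. We show that, with high probability,
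$$r_{j+1}\le R_j/4,\qquad j=1,\dots,L-1.\tag{6}$$

*Step 1: forced runs.* Fix $j<L$. A *plan* is a list of $R\le d$ labels of Bob of levels at least $j$, each with the number of its round. By (4), there are at most $e^{\theta R/32}$ plans of length $R$.

Fix a plan. In the *forced run*, Bob performs only the tests of levels below $j$. When they all fail, he inserts the next label of the plan if it belongs to the current round, and ends the round otherwise. If the labels of levels at least $j$ in the true run form this plan, the two runs agree.

Let $o_i$ be the forced record just before the $i$-th planned label, and let $\xi_i$ be the vector of that label. (If this insertion never takes place, the events defined below for the index $i$ are empty.) Let $\mathcal G_i$ be generated by $F_1,\dots,F_{j-1}$, the space $V:=F_j+F_{j+1}$, the rows of $B$ outside $W_{j+1}$, the record $o_i$, and $BX(o_i)$.

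These $\sigma$-fields increase with $i$, and $b_i:=P_VB\xi_i$ is measurable with respect to all later ones. By (P1), the *split* of $V$ into $F_j$ and $F_{j+1}$ is uniform given $B$ and all the $\mathcal G_i$.

*Step 2: one label of level $j+1$.* Suppose that the $i$-th planned label has level $j+1$. If the true run follows the plan, then $\xi_i$ satisfies (5) at level $j+1$ but not at level $j$.

Set $\kappa:=e^{\theta-\theta_j}$. Call $b\in V$ *heavy* if the ball of radius $\tau^{-j}/4$ around it has mass at least $\kappa$ under the law of $b_i$ given $\mathcal G_i$. Call it *light* otherwise.

By Lemma 4.1, the heavy points can be divided into at most $1/\kappa$ cells of diameter at most $\tau^{-j}$. Let $\mathcal G_i'$ be obtained from $\mathcal G_i$ by adding the split and $P_{F_{j+1}}B$. The law of $B$ given $\mathcal G_i'$ is $\nu_{j,o_i,B}$. If $b_i$ is heavy and (5) fails at level $j$, then $b_i$ lies in a cell whose probability given $\mathcal G_i'$ is less than $e^{-\theta_j}$. We call this event $\mathcal H_i$. It satisfies
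$$\Pr(\mathcal H_i\mid\mathcal G_i')\le e^{-\theta_j}/\kappa=e^{-\theta}.\tag{7}$$

Now restrict the law of $b_i$ given $\mathcal G_i$ to the light points of norm at most $N^{37}$. We apply Lemma 4.2 to this measure, in units of $\tau^{-j}/4$, with radius at most $4N^{38}$ and random subspace $F_{j+1}$. Call the split *exceptional* for $i$ if the conclusion of that lemma fails. By (4), this has probability at most $e^{-2d\theta_1}$.

By Lemma 4.1 and (P2), condition (5) at level $j+1$ places $P_{F_{j+1}}b_i$ in a union of at most $e^{\theta_{j+1}}$ balls of radius $2\tau^{-j-1}$. This union is determined by $\mathcal G_i$ and the split. Let $\mathcal L_i$ be the event that the split is not exceptional, that $b_i$ is light with norm at most $N^{37}$, and that $P_{F_{j+1}}b_i$ lies in this union. Then
$$\Pr(\mathcal L_i\mid\mathcal G_i,\text{split})\le e^{\theta_{j+1}}\cdot2(68N^{38})^d\kappa\le e^{-\theta}.\tag{8}$$

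*Step 3: proof of (6).* Let the plan contain $r>R/4$ labels of level $j+1$. Suppose that the true run follows it, that $\|B\|\le N$, and that the split is never exceptional. Then $\mathcal H_i$ or $\mathcal L_i$ occurs at each of these $r$ indices, and one of the two types occurs at least $r/2$ times.

Each type is adapted to its own filtration. By (7) and (8), the probability is therefore at most $2\cdot2^re^{-\theta r/2}$. Summing over $j$ and over the plans, we find that (6) fails while $\|B\|\le N$ with probability at most
$$L\sum_{R=1}^de^{\theta R/32}\Big(2(2e^{-\theta/2})^{R/4}+d\,e^{-2d\theta_1}\Big)\le\tfrac12e^{-\theta/20}.$$

Downward induction turns (6) into $R_{j+1}\le R_j/2$. Indeed, this is clear for $j=L-1$, and $R_{j+2}\le R_{j+1}/2$ implies $R_{j+1}\le2r_{j+1}\le R_j/2$. Thus $r_L\le d\,2^{1-L}<1$, so the test of level $L$ never succeeds. Moreover, $R_1\le2r_1$.

*Step 4: the first level.* Fix a sequence of $C$ bits together with at most $2r$ labels of Bob, of which $r$ have level $1$. Consider one of these $r$ labels, with vector $\xi$ and preceding record $o$.

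Given the blocks, the rows of $B$ outside $F_1$, and $BX(o)$, the vector $P_{F_1}B\xi$ is Gaussian with standard deviation at least $N$ in each of $m$ directions. By Lemma 4.1 and (P2), condition (5) confines it to at most $e^{\theta_1}$ balls of radius at most $1$. This has conditional probability at most $e^{\theta_1}N^{-m}$.

We multiply along the record and take a union bound over the sequences. The probability that $r_1=r$ and $R_1\le2r$ is then at most $2^CN^{-mr/2}$. For $r>4C/(m\log_2N)$ this is at most $N^{-mr/4}$, and these terms sum to less than $\frac12e^{-\theta/20}$. In the remaining case, $R_1\le8C/(m\log_2N)=Q/2$. ∎

## 7 Proof of Theorem 5.1: Simulation

### 7.1 Rank-one perturbations

Fix $t<C$ and a function $g$ from records of $t+1$ complete rounds to $\{0,1\}$. An *outcome* $\omega$ consists of the record $o$ of the first $t$ rounds and of the value of $g$ after the next round. Let $\Phi_\omega(\Gamma)$ be its probability given $\Gamma$, and set $\rho:=N^{-20}$.

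**Lemma 7.1** *Let $0\preceq\Gamma\preceq2I$. For each $\omega$, choose $\alpha_\omega\perp Y(o)$ and $\beta_\omega\perp X(o)$ of norm at most $\rho$, and stack them into $v_\omega\in\mathbb R^{2d}$. Then*
$$\sum_\omega\big(\Phi_\omega(\Gamma)-\Phi_\omega(\Gamma+v_\omega v_\omega^{\mathsf T})\big)_+\le4N^{-14}.$$

*Proof.* We combine the cut-and-paste argument used for set disjointness [19, 20] with the Fourier approach to projections of measures [21].

*Step 1: reduction to one node.* Replace $A_H$ by $A_H+f\alpha^{\mathsf T}$ and $B_H$ by $B_H+f\beta^{\mathsf T}$. The new pair has Gram matrix $\Gamma+vv^{\mathsf T}$, where $v$ stacks $\alpha$ and $\beta$. Its law is invariant under the orthogonal maps of $H$. It is therefore distributed as in the encoding with $\Gamma+vv^{\mathsf T}$ in place of $\Gamma$.

By (P1) and (P3),
$$\Phi_\omega(\Gamma+vv^{\mathsf T})=\mathbb E\,[u_\omega(\alpha)\,w_\omega(\beta)],$$
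where $u_\omega$ and $w_\omega$ are the probabilities, given the blocks and $(O,f)$, that Alice and Bob are consistent with $\omega$. The condition on $g$ is assigned to the sender of round $t+1$.

Nonnegative numbers satisfy $uw-u'w'\le w(u-u')_++u(w-w')_+$. By symmetry, it suffices to prove
$$\mathbb E\sum_\omega u_\omega(0)\big(w_\omega(0)-w_\omega(\beta_\omega)\big)_+\le2N^{-14}.\tag{9}$$

We condition as in Section 6.1, and also on $F_1,\dots,F_L$. The vector $f$ remains uniform on the unit sphere of $F_L$. Let $\gamma$ be the conditional law of $B$ in the reference experiment, and let $1_\omega(B)$ indicate that Bob is consistent with $\omega$. Neither depends on $f$. From now on, sums range over the outcomes consistent with $A$.

By Jensen's inequality, the left side of (9) is at most $\mathbb E\sum_\omega(p_\omega(0)-p_\omega(\beta_\omega))_+$, where
$$p_\omega(\beta):=\int1_\omega(B)\,k_\beta(B^{\mathsf T}f)\,d\gamma(B)$$
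and $k_\beta$ is the density of $N(\beta,\varepsilon^2I)$ with respect to $N(0,I)$. Completing the square gives
$$k_\beta(y)\ge k_0(y-\beta'),\qquad k_0(y)=\varepsilon^{-d}\,\mathbb E_\zeta\,e^{i\langle\zeta,y\rangle},$$
with $\beta':=\beta/(1-\varepsilon^2)$ and $\zeta\sim N(0,(\varepsilon^{-2}-1)I)$.

Call $B$ *good* for $\omega$ if $1_\omega(B)=1$, $\|B\|\le N$, and the test of level $L$ fails after $o$. This property does not depend on $f$ either. Define
$$q_\omega(y):=\int_{\rm good}k_0(B^{\mathsf T}f-y)\,d\gamma(B).$$
Then $p_\omega(\beta)\ge q_\omega(\beta')$. By Lemma 6.1 and the Gaussian tail bound on $\|B\|$,
$$\mathbb E\sum_\omega\big(p_\omega(0)-q_\omega(0)\big)\le2N^{-20}.\tag{10}$$

*Step 2: high frequencies.* Write $X:=X(o)$. Let $\psi$ be given by Lemma 4.3 on $X^\perp$, with $T=N^5$, and let $\bar q_\omega$ be the convolution of $q_\omega$ with $\psi$ along $X^\perp$. Then
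$$\sup_y|q_\omega(y)-\bar q_\omega(y)|\le\varepsilon^{-d}\,\mathbb E_\zeta\big[1\{\operatorname{dist}(\zeta,X)>N^5\}\,|\lambda_\omega(\zeta)|\big],$$
where $\lambda_\omega(\zeta):=\int_{\rm good}e^{i\langle f,B\zeta\rangle}d\gamma(B)$.

Let $\|\zeta\|\le N^{36}$ and $\operatorname{dist}(\zeta,X)>N^5$. The point $\xi\in\mathcal N$ nearest to $\zeta/N^3$ satisfies $\operatorname{dist}(\xi,X)\ge N$. Condition $\gamma$ on $\mathcal B_L(o)$ and on $BX$, which gives the measure $\nu_{L,o,B}$. For two independent samples $B,B'$ from it, put $\Delta:=P_{F_L}(B-B')$.

If $B$ is good, then (5) fails, so $\|\Delta\xi\|\le1/N$ has probability less than $e^{-\theta_L}$ over $B'$. If both samples are good and $\|\Delta\xi\|>1/N$, then $\|\Delta\zeta\|\ge N^2/2$. The Bessel formula for the Fourier transform of the sphere, together with $|J_{m/2-1}|\le1$, gives
$$\big|\mathbb E_f\,e^{i\langle f,z\rangle}\big|\le(m/\|z\|)^{m/2-1},\qquad z\in F_L.$$

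Expanding the square, the conditional version of $\lambda_\omega(\zeta)$ thus has second moment over $f$ at most $e^{-\theta_L}+N^{1-m/2}\le2e^{-3\theta}$. Integrating over $BX$, we obtain
$$\mathbb E_f|\lambda_\omega(\zeta)|\le2e^{-3\theta/2}\,\gamma(\mathcal B_L(o)).$$
Since $\sum_\omega\gamma(\mathcal B_L(o))\le2$ and $\Pr(\|\zeta\|>N^{36})\le e^{-cN}$, it follows that
$$\mathbb E\sum_\omega\sup_y|q_\omega(y)-\bar q_\omega(y)|\le\varepsilon^{-d}\big(4e^{-3\theta/2}+e^{-cN}\big)\le N^{-20}.\tag{11}$$

*Step 3: low frequencies.* The projection of $f$ onto a $d$-dimensional subspace of $F_L$ has a log-concave density, proportional to $(1-\|z\|^2)^{(m-d-2)/2}$. By Prékopa's theorem, for each fixed $B$, the even function $y\mapsto\mathbb E_fk_0(B^{\mathsf T}f-y)$ is log-concave. It is therefore largest at $0$, and $\mathbb E_fq_\omega(y)\le\mathbb E_fq_\omega(0)$ for all $y$. Lemma 4.3 now gives
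$$\mathbb E\sum_\omega|\bar q_\omega(\beta_\omega')-\bar q_\omega(0)|\le4(2d+1)N^5\rho\;\mathbb E\sum_\omega q_\omega(0)\le N^{-14}.\tag{12}$$
Adding (10), twice (11), and (12) yields (9). ∎

Let $P_o(M)$ be the probability of the record $o$ on the encoding of $M$. Because of the noise $Z$, this is a smooth function of $M$.

**Lemma 7.2** *Fix $t<C$ and $M\in\mathcal K$. For each record $o$ of $t$ complete rounds, let $U_o=y_ox_o^{\mathsf T}$, where $x_o\perp X(o)$ and $y_o\perp Y(o)$ have norm at most $1$. Then*
$$\sum_o\sum_{o'}|\partial_{U_o}P_{o'}(M)|\le N^{-5},$$
*where $o'$ ranges over the extensions of $o$ by one complete round.*

*Proof.* Let $g(o')$ record the sign of $\partial_{U_o}P_{o'}(M)$. The left side then equals $\sum_\omega|\partial_{U_o}P_\omega(M)|$, where $P_\omega(M)$ is the probability of the outcome $\omega$. Choose $s_\omega=\pm1$ so that $s_\omega\partial_{U_o}P_\omega(M)\le0$.

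We apply Lemma 7.1 with $\alpha_\omega=s_\omega\rho y_o$ and $\beta_\omega=\rho x_o$, and we average over $\Gamma$. Adding $v_\omega v_\omega^{\mathsf T}$ shifts $\tilde M$ by $s_\omega hU_o$, where $h:=\rho^2/\eta=N^{-8}$. It also shifts each entry of the diagonal blocks by at most $\rho^2$. Since $\sum_\omega\Phi_\omega=1$, Lemma 4.5 shows that undoing these latter shifts costs at most $cd^3\rho^2$ in total. Hence
$$\sum_\omega\big(P_\omega(M)-P_\omega(M+s_\omega hU_o)\big)\le5N^{-14}.$$

We expand each term to first order. By Lemma 4.5, applied to the density of $Z/N$, the Taylor remainders sum to at most $cd^4N^2h^2$. Dividing by $h$ gives the bound $(5+cd^4)N^{-6}\le N^{-5}$. ∎

### 7.2 Proof of Theorem 5.1

Let $\Lambda_o(M):=(MX(o),M^{\mathsf T}Y(o))$. For an extension $o'$ of $o$ by one round, define $\bar P_{o'}:=\mathbb E_\pi[P_{o'}\mid\Lambda_o]$.

---

**Simulation by matrix–vector queries**

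1. Start from the empty record $o$.
2. Knowing $\Lambda_o(M)$, draw an extension $o'$ with probability $k(o'\mid o)$ proportional to $\bar P_{o'}(M)$. If all these values vanish, choose any extension.
3. Query $M\xi$ for each new label of Bob, and $M^{\mathsf T}\xi$ for each new label of Alice. Abort if this would exceed $Q$ queries.
4. Set $o:=o'$ and return to Step 2. After $C$ rounds, output the bits of $o$.

---

The conditional laws of $\pi$ given $\Lambda_o$ are log-concave, with support of diameter at most $2d$. They live on translates of
$$\{U:\ UX(o)=0,\ U^{\mathsf T}Y(o)=0\}.$$
This space has an orthonormal basis of at most $d^2$ matrices $yx^{\mathsf T}$, with $x\perp X(o)$ and $y\perp Y(o)$. Lemmas 4.4 and 7.2 therefore give, for each $t$,
$$\mathbb E_\pi\sum_o\sum_{o'}|P_{o'}-\bar P_{o'}|\le2d^3N^{-5}.$$
Since $P_o=\sum_{o'}P_{o'}$, the triangle inequality yields
$$\mathbb E_\pi\sum_o\sum_{o'}\big|P_{o'}-P_o\,k(o'\mid o)\big|\le4d^3N^{-5}.$$

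These errors add over the rounds. Without the abort rule, the simulated and the true record, each taken jointly with $M$, are thus within total variation $4Cd^3N^{-5}\le N^{-3}$. By Lemma 6.1 and (3), the true record has more than $Q$ labels with probability at most $3N^{-20}$. The theorem follows. ∎

### 7.3 Proof of Corollary 5.2

Take the algorithm of Theorem 5.1 for the uniform measure $\pi$ on $\mathcal K$. Draw $U$ uniformly from $[-\delta,\delta]^{d\times d}$, and run the algorithm on $M+U$. Each query to $M+U$ costs one query to $M$.

The law of $M+U$ has density at most $\delta^{-d^2}\le\sqrt N$ with respect to $\pi$, so the simulation error is at most $N^{-1/2}$. By (3), with probability at least $p-e^{-cN}$, the true transcript gives a valid answer for a matrix within $\delta+2/N\le2\delta$ of $M$. ∎

## 8 Application: The Sign of a Determinant

**Corollary 8.1** *Let $b\ge c_1\log d$, for a large absolute constant $c_1$. Let Alice and Bob hold integer matrices $A,B\in\mathbb Z^{D\times d}$ with entries of absolute value at most $2^b$, and let $A^{\mathsf T}B$ be nonsingular. Computing the sign of $\det(A^{\mathsf T}B)$ with probability $2/3$ requires $\Omega(dDb/\log d)$ bits.*

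*Proof.* Let $N:=2^{\lfloor b/36\rfloor}$, and let $\pi$ be uniform on the Frobenius unit ball. The nodes multiply their encoded matrices by $N^{35}$, round them, and run the protocol. By (3), the rescaled product of the integer matrices is within $3/N$ of $M$ entrywise.

A standard Gaussian matrix satisfies $\Pr(\sigma_{\min}\le t/\sqrt d)\le2.35\,t$ [22], and $M$ is a radial rescaling of such a matrix. Hence $\sigma_{\min}(M)>3d/N$ with probability at least $0.99$. Theorem 5.1 then gives a $Q$-query algorithm that finds the sign of $\det M$ with probability greater than $1/2$.

We conclude with a reflection argument, as used in [23] for orthogonal matrices. Suppose that $Q<d$, and let $X$ and $Y$ be the spans of the right and left queries. The answers determine a unit vector $x$ orthogonal to $X$ and to $M^{\mathsf T}Y$. The map $M\mapsto M(I-2xx^{\mathsf T})$ preserves the answers and the conditional law of $M$, but it reverses the sign of the determinant. The success probability is then exactly $1/2$, a contradiction. Thus $Q\ge d$, that is, $C\ge dm\log_2N/16$. ∎

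Sending one entire factor is therefore optimal up to $O(\log d)$. Through (1), the sign of the determinant of a row-partitioned $n\times n$ matrix requires $\Omega(n^2b/\log^4n)$ bits. In contrast, singularity can be decided with $O(n^2\log(nb))$ bits, by working modulo a random prime.

## 9 Future Research Questions

Three questions remain open.

First, Corollary 5.2 needs entries of order $d^2\log(1/\delta)$ bits. With $O(\log d)$ bits, we have proven the simulation only for log-concave distributions. We do not know whether it holds for every input at this precision and inner dimension.

Second, the product $A^{\mathsf T}B$ is polynomially smaller than its factors. Our results therefore do not preserve query bounds that depend sharply on a small condition number of the matrix (1).

Third, the proof relies on the rectangle property of classical protocols. Quantum lower bounds for real matrix–vector queries have recently been obtained [23, 24], and it would be of interest to lift them as well.

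## 10 Conclusions

We have shown how to convert any randomized two-party protocol for a factored real matrix into an adaptive matrix–vector algorithm, losing a factor $O(\log d)$. The conversion holds for log-concave inputs at polynomial precision, and for all inputs at higher precision. In these settings, a query lower bound that tolerates a small backward error is also a lower bound for unrestricted communication.
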